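# The twisted Gan–Gross–Prasad branching law for all irreducible representations of $p$-adic $\mathrm{GL}_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/F$ be a quadratic extension of $p$-adic fields. For every irreducible representation $\pi$ of $\mathrm{GL}_n(E)$, we determine whether the restriction of $\pi$ to a unitary group maps nontrivially to the Weil representation. The total multiplicity equals a Rankin–Selberg multiplicity, and there is a corresponding identity for all Ext groups. For odd $p$, this proves the local twisted Gan–Gross–Prasad conjecture for $\mathrm{GL}(V)/\mathrm U(V)$, including its non-tempered form. The tempered case is due to Le.

## 1. Introduction

Let $E/F$ be a quadratic extension of finite extensions of $\mathbb Q_p$, with conjugation $x\mapsto\bar x$ and quadratic character $\eta$. Fix a nontrivial additive character $\psi$ of $F$ and a character $\mu$ of $E^\times$ extending $\eta$. Put $G_n=\mathrm{GL}_n(E)$ and $\nu=|\det|_E$. Characters of $E^\times$ are viewed as characters of $G_n$ through $\det$.

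There are two skew-Hermitian spaces $V$ of dimension $n$. Each gives a subgroup $\mathrm U(V)\subset G_n$ with a Weil representation $\omega_V=\omega_{V,\psi,\mu}$. For an irreducible representation $\pi$ of $G_n$ with central character $\omega_\pi$, put
$$m_V(\pi)=\dim\operatorname{Hom}_{\mathrm U(V)}(\pi,\omega_V),\qquad \pi^c(g)=\pi(\bar g),\qquad \pi^\tau=\mu\pi^c,$$
$$\epsilon(\pi)=\epsilon(\tfrac12,\pi\times\pi^{c\vee}\times\mu^{-1},\psi\circ\operatorname{tr}_{E/F})\,\omega_\pi(-1)^n\,\eta(-1)^{n(n-1)/2}.$$
Gan, Gross and Prasad [GGP, Conjecture 2.1 and §7] conjectured the following.

* (i) $m_V(\pi)\le1$ for all $\pi$.
* (ii) $\sum_Vm_V(\pi)=1$ for generic $\pi$.
* (iii) The space that contributes satisfies $\mu(\det V)=\epsilon(\pi)$.
* (iv) For $\pi$ of Arthur type, nonvanishing is governed by the condition in Theorem B below.

### Previous results

The paper [GGP] treats $n\le2$, unitary principal series and the Steinberg representation. It also proves that the higher Ext groups vanish for tempered $\pi$.

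The best general result I know is Le's theorem [L1, Theorem 1.2]: (ii) and (iii) hold for tempered $\pi$. The sequel [L2] treats tempered representations for a different twist. Its introduction records that [L1] requires $p$ odd, because of a theorem of Konno that is used in the proof of (iii).

### New results

Let $\mathcal S$ be $C_c^\infty(E^n)$ with the action $(g\phi)(v)=\nu(g)^{1/2}\phi(vg)$ on row vectors.

**Theorem A.** *Let $p$ be any prime and $\pi$ any irreducible representation of $G_n$.*

1. *There is a space $V(\pi)$, depending only on the Bernstein block of $\pi$, such that $\operatorname{Ext}^i_{\mathrm U(V)}(\pi,\omega_V)=0$ for all $i\geq 0$ when $V\not\cong V(\pi)$. For $V=V(\pi)$ we have $m_V(\pi)\le1$. If $\pi$ is generic, equality holds and the higher Ext groups vanish.*
2. *For $V=V(\pi)$,*
$$\Big(\sum_i\dim\operatorname{Ext}^i_{\mathrm U(V)}(\pi,\omega_V)\,t^i\Big)^2=\sum_i\dim\operatorname{Ext}^i_{G_n}(\pi\otimes\mathcal S,\pi^\tau)\,t^i .$$
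*In particular, for every sufficiently ramified unitary character $\xi$ of $E^\times$,*
$$m_{V(\pi)}(\pi)=\dim\operatorname{Hom}_{G_n}(\pi\times\xi,\pi^\tau).$$
3. *If $p$ is odd, then $\mu(\det V(\pi))=\epsilon(\pi)$.*

The last Hom space belongs to the branching problem for $G_n\subset G_{n+1}$. Chan [C3] characterizes its nonvanishing by "generalized GGP relevance", and Pattanayak [P] gives an algorithm that decides this condition. So Theorem A gives an effective branching law for every irreducible $\pi$. Our proofs do not use these two papers.

Write $[i]$ for the $i$-dimensional irreducible representation of the Arthur $\mathrm{SL}_2$.

**Theorem B.** *Let $p$ be any prime, and let $\pi$ be of Arthur type with parameter $M$. Then $\sum_Vm_V(\pi)=1$ if*
$$M=A_1\boxtimes[1]\ \oplus\ \bigoplus_{i\ge2}\big(A_i\boxtimes[i]\oplus A_i^\tau\boxtimes[i-1]\big)$$
*for some tempered parameters $A_i$, possibly zero. Otherwise $\sum_Vm_V(\pi)=0$.*

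Thus (i), (ii) and (iv) hold for all $p$, and all of (i)–(iv) hold for odd $p$. Le's theorem is used only for Theorem A(3), and everything else is proved without a trace formula. I do not prove the sign formula (iii) for $p=2$.

The main new result is Theorem A(2). We encode both branching problems as modules over a Hecke algebra. These modules have filtrations with the same graded pieces. A rigidity lemma (§5) shows that multiplicity one for standard modules forces the extensions to agree as well.

## 2. Two filtrations

### 2.1. Conventions

Representations are smooth and complex. Parabolic induction $\times$ and the Jacquet functors $r_{a,b}$ are normalized. We write $\operatorname{Wh}$ for the exact functor of Whittaker coinvariants. Up to isomorphism it does not depend on the nondegenerate character.

We write $\operatorname{supp}\pi$ for the cuspidal support, and define the exponent $e(\pi)$ by $|\omega_\pi(z)|=|z|_E^{n\,e(\pi)}$. A *standard module* is a product $\delta_1\times\dots\times\delta_k$ of essentially square-integrable representations with $e(\delta_1)\ge\dots\ge e(\delta_k)$. We use the classification in [Z] freely. In particular, generic irreducible representations are standard modules.

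Let $\iota(g)=w\,{}^t\bar g^{-1}w^{-1}$, where $w$ is the antidiagonal permutation matrix. The functors
$$\pi^\flat=\mu^{-1}(\pi\circ\iota),\qquad \pi^\sharp=\mu\,(\pi\circ\iota)$$
are mutually inverse and preserve standard modules. For irreducible $\pi$, the Gelfand–Kazhdan theorem gives $\pi^\flat\cong(\pi^\tau)^\vee$.

For cuspidal representations, write $\rho\to\rho'$ if $\rho\nu^{1/2}\cong\rho'^\tau$. This forces $e(\rho')=e(\rho)+\frac12$. A cuspidal support is *separated* if it contains no such pair.

Let $H_i(H,-)$ be the derived functors of coinvariants. We use three standard facts.

* $H_i(H,\pi\otimes\sigma)^*=\operatorname{Ext}^i_H(\pi,\sigma^\vee)$.
* If $H$ is unimodular and $S$ is a closed subgroup, then $H_i(H,\operatorname{ind}_S^H\sigma)=H_i(S,\sigma\delta_S^{-1})$. Here $\operatorname{ind}$ is unnormalized compact induction (Shapiro's lemma).
* Projective representations are the summands of sums of $\operatorname{ind}_K^H1$, with $K$ compact open. Projectivity is preserved by restriction to closed subgroups, by tensoring with any representation, by Jacquet functors, and by applying $\operatorname{Wh}$ to one factor of a product group.

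For representations $\pi$ of $G_n$ and $\sigma$ of $G_n\times G_n$, define
$$\Omega_i^V(\pi)=H_i(\mathrm U(V),\pi\otimes\bar\omega_V),\qquad \Omega_i=\bigoplus_V\Omega_i^V,\qquad R_i(\sigma)=H_i(G_n,\sigma\otimes\mathcal S),$$
with $G_n$ acting diagonally in the last formula. We omit the index $0$. Since $\omega_V$ is admissible and unitary, $\Omega_i^V(\pi)^*=\operatorname{Ext}^i_{\mathrm U(V)}(\pi,\omega_V)$.

### 2.2. The unitary side

For a representation $\sigma$ of $G_a\times G_b$, let $I(\sigma)$ be obtained by applying $\sharp$ to the second factor and inducing to $G_{a+b}$. Thus $I(\pi_1\boxtimes\pi_2^\flat)=\pi_1\times\pi_2$. Put
$$T_i=\Omega_i\circ I,\qquad r_d=r_{d,a-d}\boxtimes r_{d,b-d}.$$
The next lemma is a functorial form of [GGP, Proposition 4.4].

**Lemma 2.1.** *The $\mathrm U(V)$-module $I(\sigma)\otimes\bar\omega_V$ has a functorial increasing filtration indexed by $0\le d\le\min(a,b)$. The homology of its $d$-th piece is*
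$$\bigoplus_{V_1\oplus V_2\oplus\mathbb H^d\cong V}H_*\big(G_d\times\mathrm U(V_1)\times\mathrm U(V_2),\ r_d\sigma\otimes(\nu^{1/2}\boxtimes\bar\omega_{V_1}\boxtimes\bar\omega_{V_2})\big).$$
*Here $\mathbb H$ is the hyperbolic plane, $G_d$ acts diagonally, $\mathrm U(V_1)\subset G_{a-d}$, and $\mathrm U(V_2)\subset G_{b-d}$ acts after applying $\sharp$.*

*Proof.* Put $n=a+b$. Realize $I(\sigma)$ on the Grassmannian of $a$-dimensional subspaces $X\subset V$, and let $X_0=X\cap X^\perp$. The open sets $\dim X_0\le d$ give the filtration.

By Witt's theorem, the orbits with $\dim X_0=d$ correspond to the pairs $V_1=X/X_0$ and $V_2=X^\perp/X_0$ in the formula. The stabilizer is
$$S=(G_d\times\mathrm U(V_1)\times\mathrm U(V_2))\ltimes N,$$
where $N$ is the unipotent radical of the stabilizer of $X_0$. An element $g\in G_d$ acts on $X_0$ by $g$ and on $V/X_0^\perp$ by $\iota(g)$.

Let $N'\subset N$ be the subgroup fixing $X_0^\perp$ pointwise. It acts trivially on $X$ and on $V/X$. The quotient $N/N'$ is the product of the unipotent radicals of type $(d,a-d)$ in $\mathrm{GL}(X)$ and of type $(b-d,d)$ in $\mathrm{GL}(V/X)$. The mixed model of the Weil representation gives [GGP, Lemma 4.7]
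$$(\bar\omega_V)_{N'}=\mu^{-1}\nu^{1/2}\boxtimes\bar\omega_{V_1}\boxtimes\bar\omega_{V_2},$$
with $N$ acting trivially.

Apply Shapiro's lemma, and take coinvariants first under $N'$ and then under $N/N'$. The character $\mu^{-1}$ cancels the character coming from $\sharp$. Powers of $\nu$ on $G_d$ come from normalized induction, the Jacquet functors, the Weil representation and $\delta_S^{-1}$. Their exponents add up to
$$\tfrac n2+\tfrac{n-2d}2+\tfrac12-(n-d)=\tfrac12.\qquad\square$$

If $\sigma$ is projective, the higher homology of every piece vanishes. Hence the $T_i$ are the derived functors of $T$. For projective $\sigma$, the space $T(\sigma)$ has a functorial increasing filtration with pieces
$$T^{[d]}(\sigma)=\big((\Omega\boxtimes(\Omega\circ\sharp))(r_d\sigma)\otimes\nu^{1/2}\big)_{G_d}.\tag{2.1}$$
The two functors are applied to the factors $G_{a-d}$ and $G_{b-d}$.

**Corollary 2.2.** *Let $\pi_1,\pi_2$ have finite length. Then*
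$$\Omega_*^V(\pi_1\times\pi_2)=\bigoplus_{V_1\oplus V_2\cong V}\Omega_*^{V_1}(\pi_1)\otimes\Omega_*^{V_2}(\pi_2)$$
*in each of the following cases.*

* *(a) There is no relation $\rho\to\rho'$ with $\rho\in\operatorname{supp}\pi_1$ and $\rho'\in\operatorname{supp}\pi_2$.*
* *(b) $\pi_1=\delta_1$ and $\pi_2=\delta_2\times\dots\times\delta_k$, where $\delta_1\times\dots\times\delta_k$ is standard.*

*Proof.* Let $d>0$. Let $\alpha\boxtimes\alpha'$ and $\beta'\boxtimes\beta$ be irreducible subquotients of $r_{d,a-d}\pi_1$ and $r_{b-d,d}\pi_2$. By the Künneth formula, it suffices to show that
$$H_*(G_d,\alpha\otimes\beta^\flat\nu^{1/2})^*=\operatorname{Ext}^*_{G_d}(\alpha\nu^{1/2},\beta^\tau)$$
vanishes. In case (a), the cuspidal supports differ. In case (b), the geometric lemma and [Z, 9.5] give $e(\alpha)\ge e(\delta_1)\ge e(\beta)$, so the central characters differ. $\square$

### 2.3. The Rankin–Selberg side

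**Lemma 2.3.** *For a projective representation $\sigma$ of $G_n\times G_n$, the space $R(\sigma)$ has a functorial increasing filtration with pieces*
$$R^{[d]}(\sigma)=\big((\operatorname{Wh}\boxtimes\operatorname{Wh})(r_d\sigma)\otimes\nu^{1/2}\big)_{G_d},\qquad0\le d\le n.\tag{2.2}$$

*Proof.* Let $P_k=G_{k-1}\ltimes U_k$ be the mirabolic subgroup, and let $\Phi^-,\Psi^-$ be the normalized functors of [BZ, §3].

Evaluation at $0$ maps $\mathcal S$ onto $\nu^{1/2}$, with kernel $\operatorname{ind}_{P_n}^{G_n}\nu^{1/2}$. The quotient gives the piece $d=n$. By Shapiro's lemma, the kernel contributes $H_*(P_n,\sigma\nu^{-1/2})$.

Put $\sigma_k=(\Phi^-\boxtimes\Phi^-)^{n-k}\sigma$. Its coinvariants under the diagonal $U_k$ form a representation of $G_{k-1}\ltimes((U_k\times U_k)/U_k)\cong P_k$. Apply the exact sequence [BZ, 3.2(e)] to this representation, followed by Shapiro's lemma. For $k\ge2$ we obtain a long exact sequence
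$$\cdots\to H_i(P_{k-1},\sigma_{k-1}\nu^{-1/2})\to H_i(P_k,\sigma_k\nu^{-1/2})\to H_i\big(G_{k-1},(\Psi^-\boxtimes\Psi^-)\sigma_k\otimes\nu^{1/2}\big)\to\cdots.$$
Now $(\Psi^-\boxtimes\Psi^-)\sigma_k=(\operatorname{Wh}\boxtimes\operatorname{Wh})(r_{k-1}\sigma)$ is projective. So the sequences in degree $0$ are short exact. Finally, $H_0(P_1,\sigma_1)=R^{[0]}(\sigma)$. $\square$

The following reduction is also used in [C1].

**Lemma 2.4.** *Let $\pi,\pi'$ be representations of $G_n$ of finite length. Let $\xi$ be a character that is not inertially equivalent to any member of $\operatorname{supp}\pi$ or $\operatorname{supp}\pi'^\vee$. Then*
$$R_i(\pi\boxtimes\pi')^*=\operatorname{Ext}^i_{G_n}(\pi\otimes\mathcal S,\pi'^\vee)\cong\operatorname{Ext}^i_{G_n}(\pi\times\xi,\pi'^\vee).$$
*If $\pi$ and $\pi'$ are standard, then $\dim R(\pi\boxtimes\pi')=1$.*

*Proof.* Realize $\pi\times\xi$ on the space of hyperplanes in $E^{n+1}$. The hyperplanes not containing the last basis vector form an open set isomorphic to $E^n$. This gives
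$$0\to\pi\otimes\mathcal S\to(\pi\times\xi)|_{G_n}\to(\pi|_{G_{n-1}})\times\xi\nu^{-1/2}\to0.$$
The quotient shares no Bernstein block with $\pi'^\vee$, which proves the first assertion.

Chan [C2, Theorem 1.1] proved that $\dim\operatorname{Hom}_{G_n}(\Pi,\Pi'^\vee)=1$ for standard modules $\Pi$ of $G_{n+1}$ and $\Pi'$ of $G_n$. If $\pi$ is standard, then $\pi\times\xi$ is isomorphic to a standard module. This gives the second assertion. $\square$

## 3. Uniqueness for cuspidal representations

**Proposition 3.1.** *If $\rho$ is irreducible and cuspidal, then $\dim\Omega(\rho)\le1$ and $\Omega_i(\rho)=0$ for $i>0$.*

We use the Gelfand–Kazhdan method, with Hakim's idea [H] that almost all double cosets suffice for cuspidal representations.

*Proof.* We may assume that $\rho$ is unitary. The groups $\mathrm U(V)$ lie in $G^0=\ker\nu$. The restriction $\rho|_{G^0}$ is a finite sum of compact irreducible representations, so it is projective and injective. Projectivity gives the vanishing for $i>0$.

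**Step 1: enough functionals.** Put $H=\mathrm U(V)$. Let $\mathcal L_V\subset\operatorname{Hom}_H(\rho,\omega_V)$ be spanned by the maps
$$\ell_{v,\phi_0}(w)=\int_H\langle\rho(h)w,v\rangle\,\omega_V(h)^{-1}\phi_0\,dh.$$
Matrix coefficients embed $\rho|_{G^0}$ as a direct summand of some $C_c^\infty(G^0)^k$. Integration over $H$ identifies $(C_c^\infty(G^0)\otimes\bar\omega_V)_H$ with $\operatorname{ind}_H^{G^0}\bar\omega_V$. Hence $\mathcal L_V$ separates the points of $\Omega^V(\rho)$. It suffices to prove $\sum_V\dim\mathcal L_V\le1$.

**Step 2: relative characters are functions.** Let $V'$ be a space of dimension $n$, possibly equal to $V$, and put $H'=\mathrm U(V')$. For $\ell\in\mathcal L_V$ and $\ell'\in\mathcal L_{V'}$, define
$$\Theta_f(\phi',\phi)=\sum_w\langle\ell\rho(f)w,\phi\rangle\langle\phi',\ell'w\rangle,\qquad f\in C_c^\infty(G_n).$$
The sum is over an orthonormal basis of $\rho^K$, for any sufficiently small compact open $K$. Every operator $\langle\,\cdot\,,v'\rangle v$ has the form $\rho(f)$, and for such $f$,
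$$\Theta_f(\phi',\phi)=\langle\ell v,\phi\rangle\langle\phi',\ell'v'\rangle.\tag{3.1}$$

For $\ell=\ell_{v,\phi_0}$ and $\ell'=\ell_{v',\phi_0'}$, we claim that $\Theta_f=\int f(g)\Theta_g\,dg$, where
$$\Theta_g(\phi',\phi)=\int_H\int_{H'}\langle\rho(hgh'^{-1})v',v\rangle\,\langle\phi_0,h\phi\rangle\,\langle h'\phi',\phi_0'\rangle\,dh'\,dh.$$
Only absolute convergence of the triple integral needs checking.

Let $\Xi$ be the Harish-Chandra function of $G_n$. It dominates the coefficients of $\rho$, and the doubling principle gives
$$\int|f(g)|\,\Xi(hgh'^{-1})\,dg\ll\Xi(h)\Xi(h').$$
So we need $\int_H\Xi(h)|\langle\phi_0,h\phi\rangle|\,dh<\infty$. This is Xue's estimate ([X]; see also [GGP, §2.3]), which we recall.

Take a split torus element $a$ of $H$ with coordinates $|a_1|\le\dots\le|a_r|\le1$, and let $\delta_0$ be the modulus character of the minimal parabolic of $H$. The Cartan double coset of $a$ has volume $\ll\delta_0(a)^{-1}$. On that coset, $\Xi$ is bounded by $\delta_0(a)$ times a polynomial in the $\log|a_i|$. The coefficient of $\omega_V$ is $\ll|a_1\cdots a_r|^{1/2}$, by the mixed model. The resulting series converges, which proves the claim.

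The Weil representations have countable dimension. Therefore, for all $\ell,\ell'$, the distribution $\Theta$ is represented by sesquilinear forms $\Theta_g$ defined on an $H\times H'$-invariant conull set. They satisfy
$$\Theta_{hgh'}(\phi',\phi)=\Theta_g(h'\phi',h^{-1}\phi).\tag{3.2}$$

**Step 3: regular double cosets.** Write $b,b'$ for the two forms, and define $A$ by $b(gv,gw)=b'(Av,w)$. For almost every $g$, the self-adjoint operator $A$ has distinct eigenvalues. Then $F[A]=\prod K_i$ is a product of fields, and $V'$ is free of rank one over
$$L=E[A]=\prod L_i,\qquad L_i=K_i\otimes_FE.$$
Write $b'=\operatorname{tr}_{L/E}\beta$ with $\beta$ skew-Hermitian over $L$. The norm-one group $L^1$ preserves both $b'$ and $b(g\,\cdot,g\,\cdot)$. By (3.2), $\Theta_g$ is $L^1$-invariant.

Suppose some component $A_i$ is not a norm from $L_i$. Then $L_i$ is a field. The two Weil representations restrict on $L_i^1$ to multiples of the rank-one Weil representations for $\beta_i$ and $A_i\beta_i$. Both have the data $(\psi\circ\operatorname{tr}_{K_i/F},\mu\circ N_{L_i/E})$. Indeed, the splittings are determined by their restrictions to the Siegel Levi of the doubled unitary group [HKS, §1], and there $\det_E=N_{L_i/E}\circ\det_{L_i}$.

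By rank-one theta dichotomy ([HKS]; [GGP, Theorem 3.1]), these two representations have no character in common. Hence $\Theta_g=0$.

If $V\not\cong V'$, then $\det A$ is not a norm from $E$, so such a component always exists. Thus $\Theta=0$, and (3.1) shows that $\mathcal L_V=0$ or $\mathcal L_{V'}=0$.

**Step 4: symmetry.** Now let $V=V'$. Let $c$ be conjugation of coordinates in an orthogonal basis, so that $b(cv,cw)=-\overline{b(v,w)}$. Put $g^\dagger=cg^*c$, where $*$ is the adjoint for $b$. This is a conjugate of transposition. By Gelfand–Kazhdan, there is an antiunitary operator $C$ on $\rho$ with $C\rho(g)^{-1}C^{-1}=\rho(g^\dagger)$.

Let $U(v)$, for $v\in V$, be the Heisenberg operators on $\omega_V$. By Stone–von Neumann, there is an antiunitary $J$ with $JU(v)J^{-1}=U(cv)$. It satisfies $J\omega_V(h)J^{-1}=\omega_V(chc)$, because the transported splitting has character $\overline{\mu(\bar x)}=\mu(x)$. Therefore
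$$\widetilde\Theta_g(\phi',\phi)=\Theta_{g^\dagger}(J^{-1}\phi,J^{-1}\phi')$$
also satisfies (3.2). We claim that $\widetilde\Theta_g=\Theta_g$ almost everywhere.

By Step 3, both forms vanish unless $A=\bar ll$ for some $l\in L^\times$. In that case $gl^{-1}\in H$, so we may assume $g=l$.

Identify $V$ with $L$, and let $c_0$ be conjugation on $L$. Then $h_0=c_0c$ lies in $H$, and $h_0g^\dagger h_0^{-1}=g$. With $J_0=\omega_V(h_0)J^{-1}$, we get
$$\widetilde\Theta_g(\phi',\phi)=\Theta_g(J_0\phi,J_0\phi'),\qquad J_0U(v)J_0^{-1}=U(\bar v).$$

The map $\phi'\otimes\bar\phi\mapsto\langle U(\cdot)\phi',\phi\rangle$ identifies $\omega_V\otimes\bar\omega_V$ with $C_c^\infty(L)$. Since $g$ commutes with $L^1$, the form $\Theta_g$ becomes an $L^1$-invariant distribution on $L$. The form $\widetilde\Theta_g$ becomes its image under $v\mapsto-\bar v$.

Every $L_i^1$-invariant distribution on $L_i$ is invariant under this map. If $L_i$ is a field, then $L_i^1$ is compact and the map preserves its orbits. If $L_i=K_i^2$, this is the case $n=1$ of [AGRS]: a distribution invariant under all maps $(x,y)\mapsto(tx,t^{-1}y)$ is invariant under $(x,y)\mapsto(y,x)$. Applying this one factor at a time proves the claim.

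Finally, evaluate $\Theta=\widetilde\Theta$ at the function $f$ of (3.1). The function $g\mapsto f(g^\dagger)$ acts on $\rho$ by $\langle\,\cdot\,,Cv\rangle Cv'$. Hence
$$\langle\ell v,\phi\rangle\langle\phi',\ell'v'\rangle=\langle J\ell'Cv,\phi\rangle\langle\phi',J\ell Cv'\rangle .$$
If we fix $\ell'\neq0$, every $\ell$ is therefore proportional to $J\ell'C$. So $\dim\mathcal L_V\le1$. $\square$

## 4. Standard modules and separated supports

**Proposition 4.1.**

1. *If $\pi$ is a standard module, then $\Omega_*(\pi)$ is one-dimensional and lies in degree $0$. For cuspidal $\rho$, let $V(\rho)$ be the space that contributes. The space that contributes for $\pi$ is*
$$V(\pi):=\bigoplus_{\rho\in\operatorname{supp}\pi}V(\rho).$$
2. *If $\pi$ is irreducible with separated support, then $\Omega_i(\pi)=0$ for $i>0$, and $\dim\Omega(\pi)=\dim\operatorname{Wh}(\pi)$.*

*Proof.* Fix a separated support, and let $\Pi$ be the product of its members in any order. Corollary 2.2(a) and Proposition 3.1 give $\dim\Omega(\Pi)\le1$ and $\Omega_i(\Pi)=0$ for $i>0$.

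Every irreducible $\pi$ with this support embeds in such a $\Pi$. For $i>0$, the map $\Omega_{i+1}(\Pi/\pi)\to\Omega_i(\pi)$ is then onto. Since $\mathrm U(V)$ has finite homological dimension, descending induction on $i$ gives the vanishing in (2), for all finite-length representations with this support. This degree-shifting argument is as in [Ch].

Let $\delta$ be essentially square-integrable. Its support is separated, and it is a quotient of some $\Pi$ as above. So $\dim\Omega(\delta)\le1$.

For the lower bound, consider $\delta\times\delta^\tau\nu^{1/2}$. The top piece in Lemma 2.1 has as its $H_0$ the coinvariants of $\delta\otimes\delta^\vee$, which are nonzero. Hence $\Omega(\delta\times\delta^\tau\nu^{1/2})\ne0$. The two factors lie on different cuspidal lines, so their product is isomorphic to the standard module $\delta^\tau\nu^{1/2}\times\delta$. Corollary 2.2(b) gives
$$\Omega(\delta^\tau\nu^{1/2})\otimes\Omega(\delta)\neq0.$$
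Thus $\dim\Omega(\delta)=1$. The surjection $\Pi\to\delta$ shows that the contributing space is $V(\delta)$.

Assertion (1) now follows from Corollary 2.2(b). For a separated support, $\dim\Omega$ and $\dim\operatorname{Wh}$ are additive. Both equal $1$ on standard modules, which form a basis of the Grothendieck group. This finishes (2). $\square$

**Proof of Theorem A(1) and A(3).** Define $V(\pi)$ by the formula above. It is unchanged by unramified twists of the $\rho$, since $\nu$ is trivial on unitary groups.

An irreducible $\pi$ is a quotient of its standard module, and equals it if $\pi$ is generic. The other constituents of the standard module have the same support and are strictly smaller in the finite partial order on multisegments. Proposition 4.1(1) and induction on this order give A(1).

For A(3), regard $\epsilon$ as a function of Langlands parameters. Let $M_1,M_2$ have dimensions $a,b$. The cross terms in $\epsilon(M_1\oplus M_2)$ are the root numbers of $W=M_1\otimes M_2^{c\vee}\otimes\mu^{-1}$ and of $W^{c\vee}$. Their product is
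$$\det W(-1)=\det M_1(-1)^b\,\det M_2(-1)^a\,\eta(-1)^{ab}.$$
The elementary factors in the definition of $\epsilon$ contribute the same sign. So $\epsilon(M_1\oplus M_2)=\epsilon(M_1)\epsilon(M_2)$.

Both sides of A(3) are thus multiplicative in the Langlands data, and both are invariant under twists by $\nu^s$. This reduces A(3) to unitary discrete series. For these it is Le's theorem [L1, Theorem 1.2(2)]. $\square$

### Bernstein theory

We recall the following facts ([BD]; [R, Chapter VI]) about a block of a product of general linear groups.

**(B1)** The block has a finitely generated projective generator $\mathcal P=\operatorname{Ind}(\rho\otimes B)$. Here $B$ is the ring of regular functions on the torus of unramified characters of the cuspidal Levi. We take inertially equivalent factors of $\rho$ to be equal.

The centre of the block is $Z=B^W$. The finite group $W$ is generated by the twists that fix $\rho$ and by the permutations of equal factors within each general linear group. Thus $Z$ is a tensor product of rings of symmetric Laurent polynomials, and $B$ is free over $Z$ of rank $|W|$. The closed points of $\operatorname{Spec}Z$ are the cuspidal supports in the block.

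For compact open $K$, the $B$-module $\mathcal P^K$ is free of finite rank. Heredity of Whittaker models gives $\operatorname{Wh}(\mathcal P)\cong B$.

**(B2)** The algebra $\mathcal H=\operatorname{End}(\mathcal P)$ contains $B$ and is finite over $Z$. If $\Phi$ is a linear right exact functor commuting with direct sums, then
$$L_i\Phi(\sigma)=\operatorname{Tor}_i^{\mathcal H}(\operatorname{Hom}(\mathcal P,\sigma),\Phi(\mathcal P)).$$

**(B3)** Induction and Jacquet functors preserve finite generation. They are compatible with the maps between centres defined by union of cuspidal supports. These maps are finite.

**Lemma 4.2.** *If $\pi$ is finitely generated and lies in a block with centre $Z$, then $\Omega(\pi)$ is a finite $Z$-module.*

*Proof.* We use induction on $n$, and we may take $\pi=\mathcal P$. For a cuspidal block, $\Omega(\mathcal P)=\Omega(\rho)\otimes B$.

Otherwise $\mathcal P=I(\sigma)$, with $\sigma$ finitely generated and projective and with $a,b>0$. Each $r_d\sigma$ is a quotient of a finite sum of products $\mathcal P_1\boxtimes\mathcal P_2\boxtimes\mathcal P_3\boxtimes\mathcal P_4$ of generators as in (B1). Such a product contributes
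$$(\mathcal P_1\otimes\mathcal P_3\nu^{1/2})_{G_d}\otimes\Omega(\mathcal P_2)\otimes\Omega(\mathcal P_4^\sharp)$$
to (2.1). Now $\mathcal P_3\nu^{1/2}$ is a summand of a finite sum of copies of some $\operatorname{ind}_K^{G_d}1$. Hence
$$(\mathcal P_1\otimes\mathcal P_3\nu^{1/2})_{G_d}\ \text{ is a direct summand of a finite sum of copies of }\ \mathcal P_1^K,\tag{4.1}$$
as a module over the centre of the block of $\mathcal P_1$. The induction hypothesis and (B3) finish the proof. $\square$

**Lemma 4.3.** *Let $S$ be a finite set of separated supports for $G_k$. Consider the representations on which every element of the Bernstein centre that vanishes nowhere on $S$ acts invertibly. On this category, the functors $\Omega$ and $\operatorname{Wh}$ are isomorphic.*

*Proof.* Work in one block and localize at $S$. Then $\mathcal H_S$ is finite over a semilocal noetherian ring. Let $\mathfrak r$ be its Jacobson radical. Put $X=\operatorname{Wh}(\mathcal P)_S$ and $Y=\Omega(\mathcal P)_S$.

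Both modules are finitely generated. The module $X$ is flat because $\operatorname{Wh}$ is exact, so it is projective. Proposition 4.1(2) and (B2) give
$$X/\mathfrak rX\cong Y/\mathfrak rY,\qquad \operatorname{Tor}_1(\mathcal H_S/\mathfrak r,Y)=0.$$
Lift the isomorphism to a map $X\to Y$. It is onto by Nakayama's lemma. Its kernel $N$ satisfies $N/\mathfrak rN=0$, so $N=0$. Now apply (B2). $\square$

## 5. A rigidity lemma

In this section, $Z$ is the local ring of a smooth complex variety at a closed point. Let $B$ be a regular domain that is finite and free over $Z$. Fix a maximal ideal $\mathfrak n$ of $B$ and a $Z$-algebra $\mathcal H\supset B$.

Let $N_0,\dots,N_l$ be nonzero $\mathcal H$-modules satisfying two conditions.

* Each $N_j$ is finitely generated and projective over a regular domain $A_j$. Here $A_j$ is a finite $Z$-algebra acting by $\mathcal H$-endomorphisms, compatibly with the action of $Z$.
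* The primes $\mathfrak p_j=\ker(Z\to A_j)$ satisfy $\mathfrak p_0=0$, and $\mathfrak p_j\not\subset\mathfrak p_i$ for $i<j$.

By the dimension formula, every prime of $A_j$ above a prime $\mathfrak q\supset\mathfrak p_j$ has height $\operatorname{ht}(\mathfrak q/\mathfrak p_j)$. Hence
$$\operatorname{Ass}_ZN_j=\{\mathfrak p_j\},\qquad\operatorname{depth}(N_j)_{\mathfrak q}=\operatorname{ht}(\mathfrak q/\mathfrak p_j).\tag{5.1}$$

Let $\Sigma$ be the set of primes that are minimal over some $\mathfrak p_i+\mathfrak p_j$. It contains every $\mathfrak p_j$. Call an $\mathcal H$-module $M$ *good* if it has the following three properties.

* **(a)** It has a filtration $0=M_{-1}\subset M_0\subset\dots\subset M_l=M$ with $M_j/M_{j-1}\cong N_j$.
* **(b)** For each $\mathfrak p\in\Sigma$, the module $M_{\mathfrak p}$ is free of rank one over $B_{\mathfrak p}$, and the map $\mathcal H_{\mathfrak p}\to\operatorname{End}_{Z_{\mathfrak p}}(M_{\mathfrak p})$ is onto.
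* **(c)** $\dim M/\mathfrak nM=1$.

**Lemma 5.1.** *Any two good modules $M,M'$ are isomorphic.*

*Proof.* By (a), the associated primes of $M$ are among the $\mathfrak p_j$. By (b), only $0$ occurs, so $M$ is torsion-free. The same holds for $M'$.

Since $N_j$ is torsion for $j>0$, we may regard $M$ and $M'$ as submodules of $\mathcal V=N_0\otimes_Z\operatorname{Frac}Z$, with $M_0=M'_0=N_0$. The space $\mathcal V$ is a line over $\operatorname{Frac}B$. We will show that $M=M'$.

**Step 1: the filtration is intrinsic.** Let $\mathfrak p=\mathfrak p_j$. For $k>j$ we have $(N_k)_{\mathfrak p}=0$. So $(N_j)_{\mathfrak p}$ is a nonzero quotient of $M_{\mathfrak p}/\mathfrak pM_{\mathfrak p}$, which is simple by (b). Therefore
$$(M_{j-1})_{\mathfrak p}=\mathfrak pM_{\mathfrak p},\qquad(N_j)_{\mathfrak p}\cong M_{\mathfrak p}/\mathfrak pM_{\mathfrak p}.\tag{5.2}$$
Since $N_j$ embeds in $(N_j)_{\mathfrak p_j}$, it follows that
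$$M_i=M\cap\bigcap_{j>i}\mathfrak p_jM_{\mathfrak p_j}.\tag{5.3}$$

**Step 2: local equalities.** Let $\mathfrak p$ have height one. If it is not one of the $\mathfrak p_j$, then $M_{\mathfrak p}=(N_0)_{\mathfrak p}$. If $\mathfrak p=\mathfrak p_j$, then only $N_0$ and $N_j$ survive at $\mathfrak p$, and (5.2) gives $M_{\mathfrak p}=\mathfrak p^{-1}(N_0)_{\mathfrak p}$. So $M$ and $M'$ agree at all primes of height one.

A finite free module over a normal noetherian domain is the intersection of its localizations at primes of height at most one. By (b), $M_{\mathfrak p}=M'_{\mathfrak p}$ for all $\mathfrak p\in\Sigma$.

By (c), $M_{\mathfrak n}$ and $M'_{\mathfrak n}$ are principal fractional ideals of $B_{\mathfrak n}$. Height-one primes of $B$ lie above height-one primes of $Z$, so these two ideals are also equal.

Localization commutes with finite intersections. Thus (5.3) gives, for all $i$,
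$$(M_i)_{\mathfrak p}=(M'_i)_{\mathfrak p}\quad(\mathfrak p\in\Sigma),\qquad(M_i)_{\mathfrak n}=(M'_i)_{\mathfrak n}.\tag{5.4}$$

We now prove $M_j=M'_j$ by induction on $j$. Let $j>0$, assume $M_{j-1}=M'_{j-1}$, and put $Q=\mathcal V/M_{j-1}$. Property (a) gives injections $\varphi,\varphi':N_j\to Q$ with images $M_j/M_{j-1}$ and $M'_j/M_{j-1}$.

**Step 3: the injections differ generically by a unit.** Put $\mathfrak p=\mathfrak p_j$, let $k$ be its residue field, and put $S=(N_j)_{\mathfrak p}$. By (b) and (5.2), $S$ is free of rank one over $k\otimes_ZB$, and $\operatorname{End}_{\mathcal H}S=k$. In particular $\operatorname{Frac}A_j=k$.

By (5.4), there is $u\in k^\times$ with $\varphi'_{\mathfrak p}=\varphi_{\mathfrak p}\circ u$. Moreover, (5.4) gives $u(N_j)_{\mathfrak n}=(N_j)_{\mathfrak n}$ inside $S_{\mathfrak n}$.

Let $\mathcal O$ be the localization of $A_j$ at a height-one prime, with uniformizer $\varpi$. The ring $C=\mathcal O\otimes_ZB_{\mathfrak n}$ is faithfully flat over $\mathcal O$. It therefore embeds in $k\otimes_ZB_{\mathfrak n}$, and $\varpi C\ne C$.

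The finitely generated $C$-module $\Lambda=\mathcal O\cdot(N_j)_{\mathfrak n}$ spans $S_{\mathfrak n}$ over $k$, so it is faithful. It satisfies $u\Lambda=\Lambda$. If $u\notin\mathcal O^\times$, this forces $\varpi\Lambda=\Lambda$. By Nakayama's lemma, an element of $1+\varpi C$ then kills $\Lambda$. Faithfulness gives $\varpi C=C$, a contradiction.

Since $A_j$ is normal, $u\in A_j^\times$. Replacing $\varphi$ by $\varphi\circ u$, we may assume $\varphi_{\mathfrak p_j}=\varphi'_{\mathfrak p_j}$.

**Step 4: the injections are equal.** Let $D$ be the image of $\varphi-\varphi'$. Suppose that it has an associated prime $\mathfrak q$. Then $\mathfrak q\supsetneq\mathfrak p_j$, because $\mathfrak p_jD=0$ and $D_{\mathfrak p_j}=0$.

Since $\mathfrak q\in\operatorname{Ass}Q$ and $\mathcal V$ is torsion-free,
$$\operatorname{Ext}^1_{Z_{\mathfrak q}}(k(\mathfrak q),(M_{j-1})_{\mathfrak q})\ne0.$$
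So for some $i<j$, the module $(N_i)_{\mathfrak q}$ is nonzero and has depth at most one. By (5.1), $\mathfrak q\supset\mathfrak p_i$ and $\operatorname{ht}(\mathfrak q/\mathfrak p_i)\le1$. As $\mathfrak p_j\not\subset\mathfrak p_i$, the prime $\mathfrak q$ is minimal over $\mathfrak p_i+\mathfrak p_j$. Hence $\mathfrak q\in\Sigma$.

By (5.4), $\varphi_{\mathfrak q}$ and $\varphi'_{\mathfrak q}$ have the same image. So $D_{\mathfrak q}$ embeds in $(N_j)_{\mathfrak q}$, whose only associated prime is $\mathfrak p_j$. This is a contradiction. Thus $D=0$ and $M_j=M'_j$. $\square$

## 6. Comparison of the two branching problems

**Theorem 6.1.** *Let $\pi_1,\pi_2$ be irreducible representations of $G_n$, each with separated support. Assume that no member of $\operatorname{supp}\pi_1$ is $\nu^{\pm1}$ times a member of $\operatorname{supp}\pi_2$. Then*
$$\Omega_i(\pi_1\times\pi_2)\cong R_i(\pi_1\boxtimes\pi_2^\flat)\qquad\text{for all }i.$$

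*Proof.* Let $\mathcal P,B,Z,\mathcal H$ belong to the block of $\pi_1\boxtimes\pi_2^\flat$, and put $r=\operatorname{rank}_ZB$. Label the closed points of $\operatorname{Spec}Z$ by pairs $(s_1,s_2)$, where $(s_1,s_2^\flat)$ is the actual cuspidal support. Let $\mathfrak m$ be the point $(\operatorname{supp}\pi_1,\operatorname{supp}\pi_2)$.

By (B2), it suffices to show that
$$T(\mathcal P)_{\mathfrak m}\cong R(\mathcal P)_{\mathfrak m}$$
as $\mathcal H_{\mathfrak m}$-modules. We will apply Lemma 5.1 over $Z_{\mathfrak m}$.

**The graded pieces.** Decompose $r_d\mathcal P$ into blocks. A block contributes to (2.2) only if its two $G_d$-components are contragredient to each other. Such a block is determined by the inertial type $\gamma$ of its first $G_d$-component. We view $\gamma$ as a multiset of inertial classes, and write $|\gamma|=d$. This gives a decomposition of $\mathcal H$-modules
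$$R^{[d]}(\mathcal P)=\bigoplus_{|\gamma|=d}N_\gamma.$$

On $N_\gamma$, the actions of the centres of the two $G_d$-components are identified. Let $A_\gamma$ be the tensor product of the centres of the first $G_d$-component and the two $G_{n-d}$-components. It is a regular domain acting on $N_\gamma$ by $\mathcal H$-endomorphisms. By (B3), $Z$ acts through the finite morphism
$$\operatorname{Spec}A_\gamma\to\operatorname{Spec}Z,\qquad(t,u_1,u_2)\mapsto(t+u_1,\ t^\tau\nu^{1/2}+u_2).$$

The relevant block component of $r_d\mathcal P$ is finitely generated and projective. So it is a summand of a finite sum of copies of a generator $\mathcal P_1\boxtimes\dots\boxtimes\mathcal P_4$. By (4.1) and (B1), $N_\gamma$ is finitely generated and projective over $A_\gamma$. For $\gamma=\varnothing$ we have $A_\gamma=Z$ and $N_\gamma\cong B$.

The image of $\operatorname{Spec}A_\gamma$ is the irreducible closed set
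$$Y_\gamma=\{(s_1,s_2):\ \text{the inertial type of the multiset }s_1\cap s_2^\tau\nu^{-1/2}\text{ contains }\gamma\}.$$
Hence $Y_\gamma\cap Y_{\gamma'}=Y_{\max(\gamma,\gamma')}$. If the free exponents of $t,u_1,u_2$ are in general position, the intersection has type exactly $\gamma$. So $Y_\gamma\subset Y_{\gamma'}$ implies $\gamma'\subset\gamma$.

List the nonzero modules $(N_\gamma)_{\mathfrak m}$ in order of nondecreasing $|\gamma|$. They satisfy the standing hypotheses of §5. Every member of $\Sigma$ is the generic point of some $Y_\gamma$.

**Property (a).** For $R(\mathcal P)_{\mathfrak m}$, this is Lemma 2.3.

For $T(\mathcal P)_{\mathfrak m}$, consider $r_d(\mathcal P_{\mathfrak m})$. By (B3), the centre of the Levi acts on it through a finite $Z_{\mathfrak m}$-algebra. The maximal ideals of this algebra correspond to the ways of splitting $\operatorname{supp}\pi_1$ and $\operatorname{supp}\pi_2$. A central element that vanishes at none of these points acts invertibly.

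Submultisets of a separated support are separated. So Lemma 4.3 applies to both $G_{n-d}$-factors, after applying $\sharp$ to the second. Also $\operatorname{Wh}\circ\,\sharp\cong\operatorname{Wh}$. These isomorphisms of functors commute with the remaining group actions and with $\mathcal H$. Comparing (2.1) with (2.2), we get
$$T^{[d]}(\mathcal P)_{\mathfrak m}\cong R^{[d]}(\mathcal P)_{\mathfrak m}.$$

**Property (b).** Let $\Phi$ be $T$ or $R$, and put $M=\Phi(\mathcal P)$. This module is finite over $Z$: for $T$ by Lemma 4.2, and for $R$ by the description of the $N_\gamma$. By (a), its generic rank is $r$.

Choose a closed point $y=(s_1,s_2)\in Y_\gamma$ at which the exponents of the members of $s_1+s_2$ are pairwise distinct modulo $\mathbb Z$. This is possible, since paired members have exponents differing by $\frac12$ and the exponents are otherwise unconstrained.

The group $W$ acts freely above $y$, so $B/yB=\mathbb C^r$. Correspondingly, $\mathcal P/y\mathcal P$ is a direct sum of $r$ copies of one generic irreducible representation $\sigma_y$. The representation $I(\sigma_y)$ is also generic and irreducible. By Proposition 4.1(1) or Lemma 2.4, $\dim\Phi(\sigma_y)=1$.

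Hence $M/yM$ is free of rank one over $B/yB$. By Nakayama's lemma, $M_y$ is cyclic over the domain $B_y$. Its generic rank shows that it is free of rank one.

Since $\mathcal P$ is projective, $\mathcal H$ surjects onto
$$\operatorname{End}(\mathcal P/y\mathcal P)=\mathrm{Mat}_r(\mathbb C)=\operatorname{End}_{\mathbb C}(M/yM).$$
By Nakayama's lemma again, $\mathcal H_y\to\operatorname{End}_{Z_y}(M_y)$ is onto. Localizing at the generic point of $Y_\gamma$ gives (b).

**Property (c).** Choose $\mathfrak n$ above $\mathfrak m$ by putting the cuspidal factors of each inertial class, in each copy of $G_n$, in order of decreasing exponent. Then
$$\mathcal P/\mathfrak n\mathcal P\cong\Pi_1\boxtimes\Pi_2^\flat,$$
where $\Pi_1,\Pi_2$ are standard modules whose factors are cuspidal.

By hypothesis, each factor of $\Pi_1$ commutes under $\times$ with each factor of $\Pi_2$. So $\Pi_1\times\Pi_2$ is also isomorphic to a standard module. Proposition 4.1(1) and Lemma 2.4 give $\dim\Phi(\mathcal P/\mathfrak n\mathcal P)=1$ for both functors.

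Both modules are therefore good, and Lemma 5.1 applies. $\square$

## 7. Proofs of Theorems A(2) and B

**Proof of Theorem A(2).** The spaces $\Omega_i(\pi)$ are finite-dimensional, by Lemma 4.2 and (B2). In view of A(1) and Lemma 2.4, it suffices to give an isomorphism of graded vector spaces
$$R_*(\pi\boxtimes\pi^\flat)\cong\Omega_*(\pi)\otimes\Omega_*(\pi).\tag{7.1}$$

Decompose $\pi$ according to cuspidal lines as $\pi=\pi_0\times\pi_1$, on $G_a\times G_b$. Here the cuspidal exponents of $\pi_0$ lie in $[0,\frac12)+\mathbb Z$, and those of $\pi_1$ lie in $[\frac12,1)+\mathbb Z$. Factors on $G_0$ are omitted.

We first claim that, for every unitary character $\chi$ of $E^\times$,
$$\Omega_*(\chi\pi_0\times\chi^c\pi_1)\cong\Omega_*(\pi).\tag{7.2}$$
Choose cuspidal representations $\kappa_0$ of $G_b$ and $\kappa_1$ of $G_a$. Take their exponents to be distinct modulo $\frac12\mathbb Z$ from each other and from all exponents in $\operatorname{supp}\pi$. Put $\Pi_1=\kappa_0\times\pi_0$ and $\Pi_2=\pi_1\times\kappa_1$. These are irreducible representations of $G_n$.

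The exponents alone show that $(\chi\Pi_1,\chi^c\Pi_2)$ satisfies the hypotheses of Theorem 6.1. That theorem, Corollary 2.2(a) and Proposition 4.1(1) give
$$\Omega_*(\chi\pi_0\times\chi^c\pi_1)\cong\Omega_*(\chi\Pi_1\times\chi^c\Pi_2)\cong R_*(\chi\Pi_1\boxtimes\chi^{-1}\Pi_2^\flat)=R_*(\Pi_1\boxtimes\Pi_2^\flat).$$
The last space does not depend on $\chi$. This proves (7.2).

Now choose a unitary $\chi$ with the following property: for all $\rho,\rho'\in\operatorname{supp}\pi$, neither of the twists $(\chi/\chi^c)^{\pm1}\rho$ is inertially equivalent to $\rho'$ or to $\rho'^\tau$.

Such a $\chi$ exists. If $\rho$ is a representation of $G_k$, a forbidden equivalence prescribes $\chi^{2k}$ on the norm-one group $E^1$, by comparing central characters. Since $E^1/(E^1)^{2k}$ is finite, this excludes only finitely many of the infinitely many characters of $E^1$.

For this $\chi$, the pair $(\chi\pi,\chi^c\pi)$ satisfies the hypotheses of Theorem 6.1. Therefore
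$$R_*(\pi\boxtimes\pi^\flat)\cong\Omega_*(\chi\pi\times\chi^c\pi).$$
The four factors $\chi\pi_0,\ \chi\pi_1,\ \chi^c\pi_0,\ \chi^c\pi_1$ lie on pairwise disjoint sets of cuspidal lines. So
$$\chi\pi\times\chi^c\pi\cong(\chi\pi_0\times\chi^c\pi_1)\times(\chi^c\pi_0\times\chi\pi_1).$$

Suppose $\rho\to\rho'$, with $\rho$ in the support of the first bracket and $\rho'$ in that of the second. Their exponents differ by $\frac12$, so one comes from $\pi_0$ and the other from $\pi_1$. Then both lie in $\operatorname{supp}\chi\pi$, or both lie in $\operatorname{supp}\chi^c\pi$. This is impossible, because these supports are separated.

So Corollary 2.2(a) applies to the two brackets. Using (7.2) for $\chi$ and for $\chi^c$ gives (7.1). $\square$

**Proof of Theorem B.** Arthur parameters $M=\bigoplus M_i\boxtimes[i]$ and $N=\bigoplus N_i\boxtimes[i]$ are called *relevant* if there are tempered parameters $A_i,B_i$ with
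$$M_i=A_i\oplus B_{i+1},\qquad N_i=B_i\oplus A_{i+1}\qquad(i\ge1).$$
The main theorem of [C1] states that, for Arthur-type representations $\Pi$ of $G_{n+1}$ and $\Pi'$ of $G_n$, one has $\operatorname{Hom}_{G_n}(\Pi,\Pi')\ne0$ exactly when their parameters are relevant.

By Theorem A, $\sum_Vm_V(\pi)$ is thus $1$ if $(M\oplus\xi\boxtimes[1],M^\tau)$ is relevant, and $0$ otherwise. The character $\xi$ does not occur in $M^\tau$, so in any such decomposition it must lie in $A_1$. The condition is therefore equivalent to relevance of $(M,M^\tau)$.

For $N=M^\tau$, descending induction on $i$ in the displayed equations gives $B_i=A_i^\tau$. So relevance means that $M_i=A_i\oplus A_{i+1}^\tau$ for all $i\ge1$. This is the stated form of $M$. $\square$
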